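# Critical exponents at the uniqueness threshold for percolation on the product of a tree and a lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Percolation on the product of a regular tree and $\mathbb Z^d$ has a phase with infinitely many infinite clusters, which ends at the uniqueness threshold $p_u$. The limit set of an infinite cluster is known to have dimension at most $1/2$ in this phase. We show that the dimension equals $1/2$ at $p_u$, and we find the critical behaviour there. At $p_u-\varepsilon$, the dimension falls short of $1/2$ by order $\sqrt\varepsilon$ when $d\ge2$, as for branching random walk, and by order $\sqrt{\varepsilon/\log(1/\varepsilon)}$ when $d=1$. Neither $d$ nor the degree needs to be large.

## 1 Introduction

On a graph that expands quickly enough, a random cluster can reach infinity without filling space. In percolation this produces a phase with infinitely many infinite clusters, followed by a second critical point at which they merge. The first critical point is well understood on many such graphs, while the second is not. We study the second on the standard example.

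Let $T$ be the regular tree of degree $b+1\ge3$ and let $d\ge1$. Keep each edge of $T\times\mathbb Z^d$ independently with probability $p$. Write $p_c$ and $p_u$ for the thresholds for existence and for uniqueness of an infinite cluster. Grimmett and Newman [7] proved $0<p_c<p_u<1$ for large $b$, and Hutchcroft [10] extended this to all $b$. Schonmann [14] showed that uniqueness fails at $p_u$ itself.

Two quantities describe the approach to $p_u$. The first is the Hausdorff dimension $\delta(p)$ of the set of ends of $T$ at which an infinite cluster accumulates, normalised so that the whole boundary has dimension $1$. The second is the operator norm $\chi_p$, on $\ell^2$, of the matrix $\tau(v,z)=\mathbb P_p(v\leftrightarrow z)$. Hutchcroft and Pan [11] proved that:

- $\delta$ increases continuously on $(p_c,p_u]$ to a value $\delta(p_u)\le1/2$, and then jumps to $1$;
- $\chi_p$ is finite for every $p<p_u$.

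The problem behind their work is whether percolation behaves like branching random walk all the way to $p_u$. For branching random walk on $T$, the dimension at the recurrence threshold is exactly $1/2$ and is approached with a square-root singularity [9, 12], while the norm of the Green function has a simple pole. We decide which of these properties hold for percolation.

Fix a root $o=(x_0,0)$ with cluster $\mathcal C$, and call $[x]=\{x\}\times\mathbb Z^d$ the *fibre* of $x\in T$.

**Theorem.** *Let $b\ge2$.*

*(i) For every $d\ge1$ we have $\delta(p_u)=1/2$. For $x$ at distance $n$ from $x_0$, both $\mathbb P_{p_u}(o\leftrightarrow[x])$ and $\mathbb E_{p_u}|\mathcal C\cap[x]|$ are $\Theta(b^{-n/2})$.*

*(ii) Suppose $d\ge2$. Then, as $\varepsilon\downarrow0$,*
$$\tfrac12-\delta(p_u-\varepsilon)=\Theta\big(\sqrt\varepsilon\big),\qquad \chi_{p_u-\varepsilon}=\Theta\Big(\frac1\varepsilon\Big).$$

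*(iii) Suppose $d=1$. Then, as $\varepsilon\downarrow0$,*
$$\tfrac12-\delta(p_u-\varepsilon)=\Theta\bigg(\sqrt{\frac{\varepsilon}{\log(1/\varepsilon)}}\bigg),\qquad \chi_{p_u-\varepsilon}=\Theta\Big(\frac{\log(1/\varepsilon)}\varepsilon\Big).$$

**Remark 1.1.** In [11] the bound $\mathbb P_p(o\leftrightarrow[x])\le C_pb^{-n/2}$ is proved for $p<p_u$, with a constant depending on $p$. The inequality $\chi_{p_u-\varepsilon}\ge c/\varepsilon$ is the general mean-field bound. To our knowledge, neither exponent was known for any $b$ and $d$.

**Remark 1.2.** For $d=1$, Yamamoto [15] studied the decay of $\tau$ along the tree and proved that the triangle condition fails at $p_u$. We do not claim the bare equality $\delta(p_u)=1/2$ as new in that case.

**Remark 1.3.** We also prove that $\sum_v\mathbb P_{p_u}(o\leftrightarrow v)^2$ is finite if and only if $d\ge2$. This sum is what separates (ii) from (iii).

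#### Sinks for the contact process and for percolation

Our starting point is the contact process–branching random walk of Fernley and Jacob [4], itself inspired by [8]. There, an infection reaching one of a chosen set of *sinks* starts an independent copy of the process, and the true dynamics are kept between sinks. The resulting branching process is controlled with weights that are exponential in the distance.

In [4] the sinks are vertices of large degree, and the purpose is to bound a survival probability. We take widely spaced fibres as sinks. This lets us show that, even at $p_u$, long connections are regularly pinched to a single edge.

Several other ideas are borrowed. Decomposing at such edges is the Ornstein–Zernike method [2]. The weights come from [10], the diagrams from [1], and the last-exit argument from [3]. Uniform multiplicative bounds followed by a differential inequality were used for random walks by Gouëzel and Lalley [5].

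#### Organisation of the paper

Section 2 gives heuristics and tools, and Section 3 proves part (i). Section 4 develops the renewal structure of one cluster. Section 5 treats the two clusters on either side of a pivotal edge, and Section 6 deduces parts (ii) and (iii). Appendix A contains a standard fact about renewal processes.

## 2 Overview

### 2.1 Why one lattice dimension is different

This subsection is heuristic and is not used in the proofs.

A typical pivotal edge for a near-critical connection lies deep in a side branch of $T$. The two arms leaving it must return along the same geodesic without meeting, so they have to stay apart in the $\mathbb Z^d$ coordinate.

A critical random walk path needs about $n^2$ steps to advance $n$ levels along a geodesic, and meanwhile moves a distance of order $n$ in $\mathbb Z^d$. The offset between the arms should therefore resemble a Cauchy walk. This walk is transient when $d\ge2$. When $d=1$ it avoids the origin for $n$ steps with probability of order $1/\log n$.

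The difficulty is to prove Cauchy scaling without a small parameter. We show that a Fourier estimate, which is easy at a fixed $p<p_u$, deteriorates at an integrable rate as $p$ increases to $p_u$.

### 2.2 Weighted sums

Write $v=(\bar v,h_v)$ for a vertex of $T\times\mathbb Z^d$, and $|h|$ for the $\ell^1$ norm. For vertices of $T$, let $|x,y,\dots|$ be the number of edges in the subtree they span. Fix a geodesic $(x_n)_{n\in\mathbb Z}$ and put
$$L_x=|\mathcal C\cap[x]|,\qquad L_n=L_{x_n},\qquad G(n)=\mathbb E L_n,\qquad q_n(h)=b^{n/2}\tau(o,(x_n,h)).$$
The *slab* $S[i,j]$ consists of the $v$ such that the closest point to $\bar v$ on this geodesic is one of $x_i,\dots,x_j$. Infinite endpoints are allowed.

For $\mu\ge0$ on $\mathbb Z^d$, write $|\mu|=\sum_h\mu(h)$ and $\hat\mu(k)=\sum_h\mu(h)e^{ik\cdot h}$, where $k\in[-\pi,\pi]^d$. Constants $c,C$, and those implicit in $\asymp$, depend only on $b$ and $d$. We take $p$ above a value $p_0\in(p_c,p_u)$, which will be increased finitely many times.

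Let $\ell$ be the height on $T$ with $\ell(x_n)=n$ for which each vertex has one neighbour above it and $b$ below. Set $w(v,z)=b^{(\ell(\bar z)-\ell(\bar v))/2}$ and $\gamma=1-1/b$. Every geodesic goes up and then down, so counting geodesics gives
$$\chi_p(k):=\sum_vw(o,v)\tau(o,v)e^{ik\cdot h_v}=\hat q_0(k)+\sum_{n\ge1}\big(2+\gamma(n-1)\big)\hat q_n(k).\tag{1}$$

Besides the Harris and BK inequalities and Russo's formula [6], we use four known facts.

- **(K1)** $\chi_p(0)=\chi_p$. This is the formula of [13] for the norm of a nonnegative kernel invariant under an amenable transitive group. Here the group is generated by the translations of $\mathbb Z^d$ and the automorphisms of $T$ preserving height differences.
- **(K2)** If $F\ge0$ is invariant under this group, then $\sum_vF(o,v)=\sum_vF(v,o)w(o,v)^2$. This is the tilted mass-transport principle [10].
- **(K3)** $p_u=\sup\{p:\chi_p(0)<\infty\}$ [11, Theorem 1.4].
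- **(K4)** For $p_c<p\le p_u$ we have $\delta(p)=1+\lim_n n^{-1}\log_bP_p(n)$. Here $P_p(n)$ is the probability that $o$ is joined to $[x_{-n}]$ by a path with heights in $[-n,0]$ [11, Lemma 2.4].

For $p'>p$, splitting a path at its sprinkled edges and using BK gives $\chi_{p'}\le\chi_p\sum_{j\ge0}(C(p'-p)\chi_p)^j$. Hence (K3) forces $\chi_{p_u}=\infty$. Splitting a path at an intermediate fibre, or at $j$ of its vertices, similarly gives
$$G(n+m)\le G(n)G(m),\qquad\sum_vw(o,v)\tau(o,v)\binom{|h_v|}{j}\le\chi_p^{j+1}.\tag{2}$$

**Lemma 2.1.** *Suppose $G(n)\le M\alpha^n$ for all $n$, with $\alpha\le b^{-2/5}$. Then for $j\le3$ and $y_1,\dots,y_j\in T$,*
$$\mathbb E[L_{y_1}\cdots L_{y_j}]\le CM^{2j-1}\alpha^{|x_0,y_1,\dots,y_j|}.$$

*Proof.* Let $y_*$ be the centre of the tripod spanned by $y_1,y_2,y_3$. Suppose $x$ is at distance $l$ from the tripod and its projection is at distance $i$ from $y_*$. Its three distances to the $y$'s then sum to $|y_1,y_2,y_3|+i+3l$. There are at most $Cb^l$ such $x$, and $b\alpha^3\le b^{-1/5}$, so
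$$\sum_x(1+|x,y_*|)\,\alpha^{|x,y_1|+|x,y_2|+|x,y_3|}\le C\alpha^{|y_1,y_2,y_3|}.\tag{3}$$

Apply the tree-graph inequality [1] and sum over the lattice coordinates. For $j=2$ the claim follows from (3). For $j=3$, two applications of (3) bound the diagram pairing $x_0$ with $y_1$ by
$$CM^5\alpha^{|x_0,y_1|+|y_2,y_3|}\sum_x\alpha^{\operatorname{dist}(x,\,y_2y_3)}.$$
Here $x$ runs over the geodesic $x_0y_1$, and $y_2y_3$ denotes the other geodesic. If the two are at positive distance $l$, the sum is at most $C\alpha^l$. If they meet in $l\ge0$ edges, it is at most $C(1+l)$, and the exponent in front exceeds the span by $l$. Both cases give the claim. The other two pairings are the same. ∎

### 2.3 Percolation–branching random walk

The following is our version of the process in [4].

**Definition 2.2.** Fix integers $N,I\ge1$, and call the fibres $[x_N],[x_{2N}],\dots,[x_{IN}]$ *sinks*. Give an independent percolation configuration to each sequence $(v_1,\dots,v_i)$ with $0\le i\le I$ and $v_j\in[x_{jN}]$. Some of these sequences are *types*, according to the following rules.

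- The empty sequence is a type, of generation $0$ and with root $o$.
- A type of generation $i<I$ *occupies* the cluster of its root in $S(-\infty,(i+1)N]$, in its own configuration. Each vertex $v_{i+1}$ it occupies in $[x_{(i+1)N}]$ gives a child type $(v_1,\dots,v_{i+1})$, with root $v_{i+1}$.
- A type of generation $I$ occupies the cluster of its root in the whole graph.

**Lemma 2.3.** *There is a coupling in which every vertex of $\mathcal C$ is occupied, and every vertex of $\mathcal C\cap S[IN,\infty)$ is occupied by a type of generation $I$.*

*Proof.* Explore $\mathcal C$ breadth first, labelling each vertex with a type and starting with the empty type at $o$. Read each unexamined edge at a vertex from the configuration of its label. A newly reached vertex inherits that label, unless it lies in the label's next sink, in which case it receives the child rooted there.

Each edge is read once, from a fresh variable, so the cluster has the correct law. Every vertex is occupied by its label. A label of generation $i<I$ is used only in $S(-\infty,(i+1)N-1]$. ∎

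## 3 General bounds on connections between fibres

By the Harris inequality,
$$\beta_p:=\lim_n\tau(o,(x_n,0))^{1/n}=\sup_n\tau(o,(x_n,0))^{1/n}.$$
This is increasing and left-continuous in $p$. By (K3) and (1), $\beta_p\le b^{-1/2}$ for $p\le p_u$.

**Proposition 3.1.** *For $p\in[p_0,p_u]$ and all $n$, we have $\beta_p^n\le G(n)\le C\beta_p^n$.*

*Proof.* The lower bound follows from submultiplicativity. By monotone convergence, it suffices to prove the upper bound for $p<p_u$.

The Harris inequality and symmetry give $\tau(o,(x_n,h))^2\le\tau(o,(x_{2n},0))\le\beta_p^{2n}$. By (2),
$$\sum_vw(o,v)\tau(o,v)\Big(1+\frac1{2\chi_p}\Big)^{|h_v|}\le2\chi_p.$$
Use the first bound for $|h|$ up to a large multiple of $n$, and the second beyond that. This shows $G(n)^{1/n}\to\beta_p$. Hence $M=\sup_n\alpha^{-n}G(n)$ is finite for every $\alpha>\beta_p$. We will bound $M$ uniformly.

Choose $m_0$, a finite connected subgraph $\Lambda$, and then $p_0<p_u$ and $\alpha_0\in(\beta_{p_u},b^{-2/5}]$, so that
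$$\mathbb P_{p_0}\big(o\leftrightarrow(x_{m_0},0)\text{ in }\Lambda\big)\ge\alpha_0^{17m_0/16}.$$
Let $R$ be the radius of $\Lambda$ about $o$. Take $p\in[p_0,p_u)$, $\alpha\in(\beta_p,\alpha_0]$ and a positive multiple $m$ of $m_0$.

String $m/m_0$ translates of $\Lambda$ from $(x_n,h)$ to $(x_{n+m},h)$, and call their union $\Lambda_h$. Let $E_h$ be the event that these two vertices are joined in $\Lambda_h$. Then $\alpha^{17m/16}\le\mathbb P(E_h)\le\alpha^m$. For $z\in[x_{2n+m}]$, put
$$F_{h,z}=\{o\leftrightarrow(x_n,h)\}\cap E_h\cap\{(x_{n+m},h)\leftrightarrow z\}.$$
Apply the Bonferroni inequality to the $h$ in one coset of $(2R+1)\mathbb Z^d$, and sum over $z$ and over cosets. With the Harris inequality this yields
$$(2R+1)^dG(2n+m)\ge\alpha^{17m/16}G(n)^2-\sum_{z,h,h'}\mathbb P(F_{h,z}\cap F_{h',z}),\tag{4}$$
where $h\ne h'$ lie in the same coset. In particular $\Lambda_h$ and $\Lambda_{h'}$ are disjoint.

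On $F_{h,z}\cap F_{h',z}$ both $E_h$ and $E_{h'}$ occur. Also, once $\Lambda_h$ and $\Lambda_{h'}$ are contracted to points, an open tree joins these two points, $o$ and $z$. This last event is independent of $E_h$ and $E_{h'}$.

Cut a minimal such tree at the contracted points. We obtain at most three edge-disjoint open trees, possibly trivial. Their terminals are $o$, $z$ and vertices of $\Lambda_h\cup\Lambda_{h'}$, and the latter can be chosen in at most $Cm^6$ ways. After BK, the sum over $z,h,h'$ factorises into moments of the kind in Lemma 2.1, whose orders $j$ add up to $3$. Every tree has a terminal in $\Lambda_h\cup\Lambda_{h'}$, so their spans add up to at least $2n-2R$.

Since $\alpha\ge p_0$, the last term in (4) is at most $Cm^6M^5\alpha^{2n+2m}$. Dividing (4) by $\alpha^{2n+17m/16}$ and taking the supremum over $n$ gives
$$M^2\le C\alpha^{-m/16}\big(M+M^5\alpha^{m/2}\big).$$
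Take the least permitted $m$ with $\alpha^m\le M^{-8}$. Then $M^2\le CM^{3/2}$, so $M\le C$. Finally, let $\alpha\downarrow\beta_p$. ∎

Define $\theta=\theta_p\ge0$ by $\beta_p=b^{-1/2}e^{-\theta}$. Since $\chi_p$ is finite exactly when $p<p_u$, the proposition and (1) show that $\theta_{p_u}=0$ and that $\theta_p>0$ for $p<p_u$. By left-continuity, $\theta_p\downarrow0$ as $p\uparrow p_u$.

Next, $P_p(n)\le G(n)$. Conversely, stringing translates of a finite subgraph, with a straight open path of bounded length at each end, gives $\liminf P_p(n)^{1/n}\ge\beta_p$. Thus (K4) and (1) give
$$\delta(p)=\frac12-\frac{\theta}{\log b},\qquad|q_n|\asymp e^{-\theta n},\qquad\chi_p\asymp\theta^{-2}.\tag{5}$$
Lemma 2.1 now holds with $\alpha=\beta_p$ and bounded $M$. Hence $\mathbb P(L_n>0)\ge G(n)^2/\mathbb E L_n^2\ge c\beta_p^n$. This proves part (i) of the theorem.

## 4 The renewal structure of one cluster

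### 4.1 Cuts

Call $i$ a *cut* of a cluster if $L_{i-1}=L_i=1$. The two vertices concerned are then joined by an open edge. The event that a given edge over $x_{i-1}x_i$ forms a cut of its cluster is the intersection of three independent events: the edge is open, and on each side the cluster of its endpoint in that half of the graph meets the endpoint's fibre only once.

In the table below we consider the cluster of $o$ in the stated slab. Each kernel is the stated factor times the probability that this cluster contains $(x_n,h)$, has no cut in $\{1,\dots,n\}$, and satisfies the stated condition.

| kernel | slab | condition | factor |
|---|---|---|---|
| $g_n(h)$ | whole graph | none | $b^{n/2}$ |
| $a_{n+1}(h)$ | $S(-\infty,n]$ | $L_n=1$ | $pb^{(n+1)/2}$ |
| $f_{n+1}(h)$ | $S[0,n]$ | $L_0=L_n=1$ | $pb^{(n+1)/2}$ |
| $\tilde a_n(h)$ | $S[0,\infty)$ | $L_0=1$ | $b^{n/2}$ |

Define $u$ and $r$ like $f$ and $\tilde a$ respectively, but allowing cuts, and set $u_0=\mathbf 1_{\{0\}}$. All these kernels are even in $h$. With convolution in $(n,h)$, the independence above gives
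$$u=\sum_{j\ge0}f^{*j},\qquad r=u*\tilde a,\qquad q=g+a*r.\tag{6}$$

Write $\varphi_k(h)=1-\cos(k\cdot h)$, and set
$$\sigma(k)=\sum_{n,h}\varphi_k(h)f_n(h),\qquad\psi(k)=1-\sum_n\hat f_n(k)=\psi(0)+\sigma(k).$$
Prescribing finitely many edges shows that $a_1(0)$, $\tilde a_0(0)$ and $f_1(0)$ are at least $c$, as is $f_3(h)$ when $|h|=1$. In particular $\sigma(k)\ge c|k|^2$.

A *gauge* is an even function $\varphi\ge0$ on $\mathbb Z^d$ with $\varphi(h+h')\le8(\varphi(h)+\varphi(h'))$. Examples are $\varphi_k$, $|h|^4$ and $\min(1,|h|/R)$. Put
$$\|\varphi\|=\sup_n\frac1{1+n}\sum_h\varphi(h)q_n(h).$$

**Lemma 4.1.** *For $p\in[p_0,p_u]$ we have $|u_n|\asymp e^{-\theta n}$, $\psi(0)\asymp\theta$ and $\|\varphi_k\|\le C\sigma(k)$. At $p_u$, the numbers $|f_n|$ form a probability distribution, and*
$$\eta_m:=b^{3m/2}\,\mathbb E_{p_u}\big[L_{3m};\text{ no cut in }(m,2m]\big]\longrightarrow0.$$

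*Proof.* Suppose $o\leftrightarrow(x_n,h)$ and $L_{-j}=L_{n+j}=0$. Open the straight paths from $o$ to $(x_{-j},0)$ and from $(x_n,h)$ to $(x_{n+j},h)$. At each vertex of these paths outside $\mathcal C$, close all other edges. This changes at most $Cj$ edges, leaves $L_0,\dots,L_n$ unchanged, and produces a translate of a configuration counted by $u_{n+2j+1}(h)$. Therefore
$$q_n(h)\le C_ju_{n+2j+1}(h)+b^{n/2}\,\mathbb P\big(o\leftrightarrow(x_n,h),\ L_{-j}+L_{n+j}>0\big).\tag{7}$$

By Lemma 2.1 the last term has sum over $h$ at most $Ce^{-\theta n}b^{-j/2}$. Fixing a large $j$ gives $|u_n|\ge ce^{-\theta n}$, with small $n$ covered by $f_1(0)\ge c$. The upper bound follows from $u_n\le\sqrt b\,q_{n-1}$.

For $p<p_u$ we get $1/\psi(0)=\sum_n|u_n|\asymp1/\theta$. At $p_u$ the renewal sequence $|u_n|$ is bounded above and away from zero. Thus $\sum_n|f_n|=1$, and the renewal theorem gives $\sum_nn|f_n|<\infty$.

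The modification preserves the absence of cuts in $(m,2m]$. Hence
$$\eta_m\le Cb^{-j/2}+C_j\,m\sum_{l>m}|f_l|.$$
Let $m\to\infty$ and then $j\to\infty$.

Finally, multiply (7) by $\varphi_k(h)$ and sum. In the tree-graph bound for the last term, distribute $\varphi_k$ over the two lines joining $o$ to $(x_n,h)$. By (3), that term contributes at most $C(1+n)b^{-j/2}\|\varphi_k\|$. Telescoping in (6) gives
$$\hat u_n(0)-\hat u_n(k)\le\sum_{i+l\le n}|u_i|\,\big(\hat f_l(0)-\hat f_l(k)\big)\,|u_{n-i-l}|\le Cn\sigma(k).$$
So $\|\varphi_k\|\le C_j\sigma(k)+Cb^{-j/2}\|\varphi_k\|$. Since $\|\varphi_k\|<\infty$, a large $j$ completes the proof. ∎

### 4.2 Long stretches without a cut

The sinks turn the convergence $\eta_m\to0$ into an exponential bound.

**Proposition 4.2.** *For $p\le p_u$, each of $|g_n|$, $|a_n|$, $|f_n|$ and $|\tilde a_n|$ is at most $Ce^{-cn}$.*

*Proof.* For a cluster reaching $[x_n]$, having no cut in $\{1,\dots,n\}$ is an increasing property. It is therefore enough to bound $|g_n|$ at $p_u$. Use Definition 2.2 with $N=3m$ and $I=\lfloor n/N\rfloor$, where $m$ is large and will be fixed below.

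A *line* is a type $(v_1,\dots,v_I)$ together with a vertex $v_{I+1}\in[x_n]$ which it occupies. Given a line, write $\mathsf t_i=(v_1,\dots,v_i)$. *Cloud* $i$ consists of $\mathsf t_i$, its children other than $\mathsf t_{i+1}$, and all their descendants. Different clouds use different configurations.

For $0\le j<I$, *window* $j$ is the union of the fibres $[x_l]$ with $jN+m\le l\le jN+2m$. We say that:

- cloud $i$ *spoils* window $j\ne i$ if it occupies a vertex there;
- cloud $i$ *spoils* window $i$ if the cluster of $\mathsf t_i$ has no cut in $(iN+m,iN+2m]$, or if another member of the cloud occupies a vertex of that window.

Let $Y_i$ be the number of windows spoiled by cloud $i$. If $\mathcal C$ reaches $[x_n]$, an unspoiled window gives a cut of $\mathcal C$, by Lemma 2.3. Hence, for every $\kappa\ge1$,
$$|g_n|\le b^{n/2}\,\mathbb E\sum_{\text{lines}}\mathbf 1\Big\{\sum_iY_i\ge I\Big\}\le\kappa^{-I}\prod_{i=0}^I\mathcal M_i[\kappa^{Y_i}].\tag{8}$$
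Here $\mathcal M_i$ is the expectation over cloud $i$ of the sum over occupied choices of $v_{i+1}$. It is multiplied by $b^{N/2}$ when $i<I$, and by $b^{(n-IN)/2}$ when $i=I$. Proposition 3.1 gives $\mathcal M_i[1]\le C_0$, with $C_0\ge1$ independent of $m$.

By Lemma 2.1, the $\mathcal M_i$-weight of the event that $\mathsf t_i$ reaches $[x_{iN-l}]$ is at most $Cb^{-l/2}$. The same lemma shows that the number of other children has $\mathcal M_i$-integral at most $C$.

Each such child has on average at most $(C_0b^{-N/2})^j\le b^{-jN/4}$ descendants $j$ generations later. The probability that it or a descendant reaches $[x_{(i+1)N+l}]$, for $l\in\mathbb Z$, is thus at most
$$C\sum_{j\ge0}b^{-jN/4}b^{-|l-jN|/2}\le Cb^{-|l|/4}.$$

A cloud is connected. To spoil $y$ windows besides its own, it must reach at least $my/2$ levels beyond its block on one side. Consequently, for $y\ge1$,
$$\mathcal M_i[Y_i\ge1]\le\eta_m+Cb^{-m/8},\qquad\mathcal M_i[Y_i\ge y+1]\le Cb^{-my/8}.$$
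Take $\kappa=4C_0$, and then $m$ so large that $\mathcal M_i[\kappa^{Y_i}]\le2C_0$. Now (8) gives $|g_n|\le2C_02^{-I}$. ∎

By (6) and $|u_n|\le C$, the connections counted by $|q_n|$ that have no cut in a given interval of length $j$ have total weight at most $Ce^{-cj}$.

### 4.3 Displacement in the lattice

From now on $p\in[p_0,p_u)$, and we take $p_0$ large enough that $\theta$ is small.

Call a family of even kernels $\mu_n\ge0$ *tame* if, uniformly in $p$ and in the gauge $\varphi$,
$$|\mu_n|\le Ce^{-cn},\qquad\sum_h\varphi(h)\mu_n(h)\le C(1+n)^C\|\varphi\|.\tag{9}$$
Write $\mu=\sum_n\mu_n$ and $\mu'=\sum_nn\mu_n$. If $\mu_n$ is tame then so is $n\mu_n$. The kernels $g,a,f,\tilde a$ are tame, by Proposition 4.2 and comparison with $q$.

**Lemma 4.3.** *If $\mu_n$ is tame, then $\sum_{|h|>R}\mu(h)\to0$ as $R\to\infty$, uniformly in $p$. Moreover,*
$$\sum_h\varphi_k(h)\mu(h)\le C\sigma(k)\log^C\Big(2+\min\Big\{\frac1\theta,\frac1{|k|}\Big\}\Big).\tag{10}$$

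*Proof.* The quantity $\|\min(1,|h|/R)\|$ is at most its value at $p_u$. That value tends to zero by dominated convergence, because $|q_n|\le C$. Together with (9), this proves the first claim.

In (10), the terms with $n\le N$ contribute at most $CN^C\sigma(k)$, by Lemma 4.1. The remaining terms contribute at most $Ce^{-cN}$. They also contribute at most $C|k|^2\theta^{-5}e^{-cN}$, by Cauchy–Schwarz and the bound $\||h|^4\|\le C\theta^{-10}$ from (2). Taking $N$ to be a large multiple of the logarithm in (10) makes this remainder at most $C|k|^2\le C\sigma(k)$. ∎

Cuts are defined in the same way along any geodesic. Consider the part of a connection beyond a cut, summed over its endpoint with the weights in (1). According as the cut is crossed upwards or downwards, its transform is
$$\chi^\uparrow(k)=\sum_n(1+\gamma n)\hat r_n(k),\qquad\chi^\downarrow(k)=\sum_n\hat r_n(k).$$
We also set $\chi^\dagger=1$, to stand for a connection that has already ended. By (6),
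$$\hat r=\frac{\hat{\tilde a}}\psi,\qquad\hat r'=\frac{\hat{\tilde a}'}\psi+\frac{\hat{\tilde a}\hat f'}{\psi^2},\qquad\hat q=\hat g+\hat a\hat r,\qquad\hat q'=\hat g'+\hat a'\hat r+\hat a\hat r'.$$
Thus $\psi^2\chi_p$ and the three functions $\psi^2\chi^s$, $s\in\{\uparrow,\downarrow,\dagger\}$, are polynomials in transforms of tame kernels. In particular,
$$\psi^2\chi_p=\gamma\hat a\hat{\tilde a}\hat f'+O(\psi),\qquad\chi^\uparrow(0)\asymp\theta^{-2},\qquad\chi^\downarrow(0)\asymp\theta^{-1}.$$
These transforms are equicontinuous, by Lemma 4.3. We can therefore fix $k_0>0$ and $p_0$ so that $\hat f'\asymp1$ and $\psi^2\chi_p\asymp1$ whenever $|k|\le k_0$.

Call a function $F$ *regular* if, uniformly in $p$ and in $|k|\le k_0$,
$$|F(k)|\le C,\qquad|F(k)-F(0)|\le C\sigma(k)\log^C(1/\theta).$$
Regularity is preserved by sums, by products, and by division by a regular function bounded away from zero. The transform of an even nonnegative kernel dominated by a tame one is regular. We conclude that
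$$\chi^s/\chi_p\ \text{ is regular},\qquad\text{and}\qquad1/\chi_p(k)=\psi(k)^2\Phi(k)\ \text{ with }\Phi\asymp1\text{ regular}.\tag{11}$$

## 5 The two clusters at a pivotal edge

### 5.1 Decomposition into segments

Russo's formula gives
$$(1-p)\,\partial_p\chi_p(k)=\sum_{v\sim o}\sum_{z,z'}w(o,z)w(o,z')e^{ik\cdot(h_{z'}-h_z)}\,\mathbb P(o\leftrightarrow z,\ v\leftrightarrow z',\ o\not\leftrightarrow v).\tag{12}$$
Here we used (K2) to move the pivotal edge to $o$. To justify the formula, integrate it on finite subgraphs and pass to the limit, with domination supplied by BK and $\chi_p<\infty$. Thus $\chi_p(k)$ is locally absolutely continuous in $p<p_u$, and (12) holds almost everywhere.

Let $\mathcal C'$ be the cluster of $v$ in an independent configuration. Consider pairs $(\mathcal C,z),(\mathcal C',z')$ with $z\in\mathcal C$ and $z'\in\mathcal C'$, weighted as in (12). Call a pair *blocked* if every path in $\mathcal C'$ from $v$ to $z'$ meets $\mathcal C$.

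Conditioning on the cluster of $o$ shows that (12) is the transform of the unblocked pairs. The transform of all pairs is $J(k)\chi_p(k)^2$, where $J(k)=2\sqrt b+2\sum_i\cos k_i$.

We split a pair at two kinds of places.

- A *joint cut* is an $i\ge2$ which is a cut of both clusters, with $z,z'\in S[i,\infty)$.
- The *exit* of either cluster, if it has one, is its first cut, along the geodesic to its own endpoint, beyond which the other cluster has no vertex.

Exits come after all joint cuts, and the regions beyond the two exits are disjoint.

The *initial segment* of a pair runs to the first joint cut, and its *middle segments* run between consecutive joint cuts. The *terminal segment* starts at the last joint cut, or at the origin if there is none. For each cluster it ends at the exit, or at the endpoint if there is no exit.

Record these two endings by $s,s'\in\{\uparrow,\downarrow,\dagger\}$. The case $s=s'=\uparrow$ is impossible, because the regions beyond two upward edges overlap.

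Changing a cluster beyond its exit affects neither the joint cuts nor the exits. By the independence at cuts, weights therefore multiply over segments, and the parts beyond the exits contribute $\chi^s(k)\chi^{s'}(k)$. Likewise, the whole pair beyond a joint cut contributes $\chi^\uparrow(k)^2$.

The *offset* at either end of a segment is the lattice coordinate of the second cluster minus that of the first. A self-avoiding path from $v$ to $z'$ traverses the segments in order. So a pair is blocked exactly when one of its segments is blocked. A segment entered with offset $0$ is blocked, and so is a segment ending in a joint cut with offset $0$.

We use the following weights, graded by the *size* $n$ of a segment, which is the larger of its two lengths in $T$:

- $A(h)$ for initial segments with outgoing offset $h$, and $A^\circ(h)$ for the unblocked ones;
- $A_{ss'}(h)$ for terminal segments starting at the origin, with outgoing offset $h$;
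- $W(h)$ for middle segments that change the offset by $h$;
- $U(h,h')$ for blocked middle segments with incoming and outgoing offsets $h,h'$;
- $V_{ss'}(h,h')$ for blocked terminal segments that follow a joint cut, with offsets $h,h'$.

**Lemma 5.1.** *The kernels $A$, $A_{ss'}$, $U^*=\sum_hU(h,\cdot)$ and $V^*_{ss'}=\sum_hV_{ss'}(h,\cdot)$ are tame.*

The proof is deferred to Section 5.3.

### 5.2 The offset walk

Let $\Gamma=\sum_{i\ge0}W^{*i}$. Splitting two independent connections counted by $u_n$ at their common cuts gives $\hat\Gamma(k)=\sum_n\hat u_n(k)^2$. Hence $|W|<1$, and $\Gamma$ is the Green function of a symmetric killed walk. Put
$$B=\Gamma(0),\qquad D(h)=\Gamma(0)-\Gamma(h)\ge0.$$

**Lemma 5.2.** *We have $\hat\Gamma\asymp1/\psi$, and so*
$$B\asymp\int_{[-\pi,\pi]^d}\frac{dk}{\psi(k)}\le C\theta^{-1/2}.\tag{13}$$
*For a tame $\mu$, the sum $\sum_h\mu(h)D(h)$ is bounded, and its part over $|h|>R$ tends to zero as $R\to\infty$, uniformly in $p$.*

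*Proof.* Let $F(\omega,k)=1-\sum_n\hat f_n(k)e^{in\omega}$. By Parseval's identity, $\hat\Gamma(k)=\frac1{2\pi}\int_{-\pi}^\pi|F(\omega,k)|^{-2}d\omega$. It suffices to show $|F|\asymp\psi(k)+|\omega|$.

We have $F=\psi(k)-i\omega\hat f'(k)+O(\omega^2)$. This gives the upper bound, and it gives the lower bound when $|k|\le k_0$ and $|\omega|$ is at most a small constant $\omega_0$. In the remaining cases use
$$\operatorname{Re}F\ge\sum_{n,h}f_n(h)\big(1-\cos(k\cdot h)\cos n\omega\big).$$
If $|\omega|>\omega_0$, the term $f_1(0)$ bounds this away from zero. If $|\omega|\le\omega_0$ and $|k|>k_0$, the terms $f_3(h)$ with $|h|=1$ do so. The last inequality in (13) follows from $\psi(k)\ge c(\theta+|k|^2)$.

Since $D(h)=(2\pi)^{-d}\int\varphi_k(h)\hat\Gamma(k)\,dk$, the bound (10) gives
$$\sum_{|h|>R}\mu(h)D(h)\le C\int\min\bigg\{\log^C\Big(2+\frac1{|k|}\Big),\ \frac1{|k|^2}\sum_{|h|>R}\mu(h)\bigg\}\,dk.$$
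The logarithm is integrable, so Lemma 4.3 and dominated convergence finish the proof. ∎

**Proposition 5.3.** *For almost every $p\in[p_0,p_u)$, we have $\partial_p\chi_p\asymp\chi_p^2/B$.*

*Proof.* All transforms in this proof are evaluated at $k=0$. Dividing by $(\chi^\uparrow)^2$ makes the pairs beyond a joint cut into a probability space. Their successive offsets form the killed walk with step $W$.

Let $\mathrm{Esc}(h)$ be the probability of never being blocked, starting from offset $h$. This requires the walk to avoid $0$, so
$$\mathrm{Esc}(h)\le1-\Gamma(h)/\Gamma(0)=D(h)/B.\tag{14}$$

Pairs with no joint cut have weight at most $\sum_{s,s'}|A_{ss'}|\chi^s\chi^{s'}\le C\theta^{-3}$. Therefore
$$0\le(1-p)\,\partial_p\chi_p-(\chi^\uparrow)^2\sum_hA^\circ(h)\,\mathrm{Esc}(h)\le C\theta^{-3}.\tag{15}$$
The upper bound follows from (14), Lemmas 5.1 and 5.2, and $\theta B\le C\theta^{1/2}$.

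For the lower bound, start from offset $0$, so that blocking is certain. Decomposing at the last blocked segment gives
$$1=\sum_{h,h'}\Gamma(h)\bigg(U(h,h')\,\mathrm{Esc}(h')+\sum_{s,s'}V_{ss'}(h,h')\frac{\chi^s\chi^{s'}}{(\chi^\uparrow)^2}\bigg)\le B\sum_{h'}U^*(h')\,\mathrm{Esc}(h')+CB\theta.$$
The last term is at most $1/4$ when $p_0$ is close enough to $p_u$. By (14) and Lemma 5.2, the terms with $|h'|>R$ contribute at most $1/4$ for some fixed $R$. Since $|U^*|\le C$, there is an $h$ with $0<|h|\le R$ and $\mathrm{Esc}(h)\ge c/B$.

For this $h$ we have $A^\circ(h)\ge c$. Indeed, let the first piece be the straight path from $o$ to $(x_2,0)$. Let the second run in $[x_0]\setminus\{o\}$ from a neighbour of $o$ to $(x_0,h)$, and then straight to $(x_2,h)$. This prescribes a bounded number of edges. Now apply (15). ∎

Decomposing at the first blocked segment instead gives information about all small $k$.

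**Proposition 5.4.** *For almost every $p$, the function $k\mapsto\partial_p(1/\chi_p(k))$ is regular, with constants independent of $p$.*

*Proof.* Let $H(h)$ be the total weight of sequences of unblocked segments that run from the origin to a joint cut with offset $h$. Let $\Gamma^0$ be the Green function of the offset walk when it is also killed at $0$. By symmetry and the strong Markov property,
$$\Gamma^0(h_0,h)\le\Gamma^0(h_0,h_0)=\Gamma(0)-\frac{\Gamma(h_0)^2}{\Gamma(0)}\le2D(h_0).$$
Thus $H(h)\le2\sum_{h_0}A(h_0)D(h_0)\le C$.

Stop a blocked pair at the end of its first blocked segment. Blocking places no further constraint on the remainder, so
$$(1-p)\,\partial_p\chi_p(k)=J(k)\chi_p(k)^2-\hat X(k)\chi^\uparrow(k)^2-\sum_{s,s'}\hat X_{ss'}(k)\chi^s(k)\chi^{s'}(k).$$
Here $X$ records the outgoing offset when that segment is initial or middle, and $X_{ss'}$ records it when the segment is terminal. These kernels are even, and the bound on $H$ gives
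$$0\le X\le A+CU^*,\qquad0\le X_{ss'}\le A_{ss'}+CV^*_{ss'}.$$
Their transforms are regular by Lemma 5.1. So is $J$, since $|k|^2\le C\sigma(k)$. Divide by $\chi_p(k)^2$ and use (11). ∎

### 5.3 Proof of Lemma 5.1

Translate a segment of size $n$ so that it starts over $x_0$. The second piece may start over a neighbour of $x_0$. The two pieces are clusters in subgraphs, and they join their starting points to vertices $z,z'$ at tree distances $n_1,n_2\le n$.

The sum of $b^{\ell(x)/2}$ over the sphere of radius $j$ about $x_0$ is at most $2(1+j)b^{j/2}$. Up to polynomial factors in $n$, we may therefore fix $\bar z,\bar z'$ and normalise probabilities by $b^{(n_1+n_2)/2}$. Increasing properties of the pieces can be bounded using clusters in the whole graph at $p_u$.

*Step 1: for a fixed incoming offset, segments of size $n$ have total weight at most $Ce^{-cn}$.* There are three cases.

- **The geodesics share at least $n/4$ edges of the ray $(x_i)_{i\ge0}$.** Outside weight $Ce^{-cn}$, each piece has a cut in $(n/8,n/4)$. Split each piece at its first such cut. By (6) and $|r_j|\le C$, the weight of its earlier cuts is bounded by a constant times their law under a renewal process. The increments have law $|f_j|$, and the delay is proportional to $|a_j|$, shifted by at most one. There is no common cut in $[2,n/8]$, so Lemma A.1 applies.

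- **They share at least $n/4$ edges off that ray.** All but at most one of these are downward steps. Given $\bar z$ and the start of the shared stretch, these steps of the second geodesic are prescribed. This gains a factor $Cb^{-n/4}$ in the sum over $\bar z'$.

- **They share fewer than $n/2$ edges.** The last $n/4$ edges of the longer geodesic then lie at distance at least $n/4-2$ from the other geodesic. Only the final one can be an exit. So either the longer piece has no cut on the rest of this stretch, or the other piece reaches the first fibre of the stretch. These events have exponentially small weight, by Proposition 4.2 and Lemma 2.1 respectively.

*Step 2: $A$ and $A_{ss'}$ are tame.* Step 1 gives the first condition in (9). The outgoing offset is a signed sum of $h_v$ and the displacements of the two pieces. Since $\varphi(h_v)\le C\|\varphi\|$, the definition of a gauge gives the second condition.

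*Step 3: $U^*$ and $V^*_{ss'}$ are tame.* Suppose a segment with incoming offset $h$ is blocked. Then some vertex $t$ of the first piece lies on a self-avoiding path of the second piece from $(x_0,h)$ to $z'$. For given $t$, the tree-graph and BK inequalities bound the probability of this by
$$\sum_{t'}\tau(o,t')\tau(t',z)\tau(t',t)\cdot\tau((x_0,h),t)\,\tau(t,z').$$

The sum over $h$ and all other lattice coordinates factorises over these five lines. Let $j$ be the distance from $\bar t$ to the union of the two geodesics. After normalisation, (3) bounds the first three lines by $Cb^{-j/2}$, and the last two are bounded by $Cb^{-j}$.

To insert a gauge, write the outgoing offset as
$$(h_{z'}-h_t)+(h_t-h_{t'})+(h_{t'}-h_z).$$
By (3), the gauge costs a further factor $C(1+n+j)\|\varphi\|$. There are at most $C(1+n)b^j$ choices of $\bar t$. The sum over $j$ converges, which proves the second condition in (9).

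For the first condition, fix a small $\zeta>0$. The same computation bounds the contribution of $j>\zeta n$ by $Cn^Cb^{-\zeta n/2}$. At most $Cnb^{\zeta n}$ choices of $\bar t$ remain.

For each of them, the number of incoming offsets that make the pieces meet in $[\bar t]$ is at most $L_{\bar t}L'_{\bar t}$, where $L'$ refers to the second piece. By Lemma 2.1 and independence, the square of this product has bounded normalised integral. Cauchy–Schwarz and Step 1 bound the remaining contribution by $Cn^Cb^{\zeta n}e^{-cn/2}$. This is exponentially small for a suitable $\zeta$. ∎

## 6 The critical exponents

### 6.1 Cauchy scaling

**Proposition 6.1.** *For $p\in[p_0,p_u)$ and $k\in[-\pi,\pi]^d$, we have $\psi(k)\asymp\theta+|k|$.*

*Proof.* The claim is clear when $k=0$ or $|k|>k_0$, so assume $0<|k|\le k_0$.

By Proposition 5.3, (13) and (5),
$$-\partial_p(1/\chi_p)\ge c\theta^{1/2}\ge c\chi_p^{-1/4}.$$
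Integrating up to $p_u$, where $1/\chi_p$ tends to zero, gives the preliminary bound
$$\theta\ge c(p_u-p)^{2/3}.\tag{16}$$

Now set $Z_p(k)=1/\chi_p(k)-1/\chi_p(0)$. By (11),
$$Z_p(k)=\sigma(k)\big(2\psi(0)+\sigma(k)\big)\Phi(k)+\psi(0)^2\big(\Phi(k)-\Phi(0)\big).$$
The second term is $O(\sigma(k)\theta^2\log^C(1/\theta))$, which is negligible against the first when $\theta$ is small. After a final increase of $p_0$, we obtain
$$Z_p(k)\asymp\sigma(k)\big(\theta+\sigma(k)\big).\tag{17}$$

Proposition 5.4, (17) and (16) now give
$$|\partial_p\log Z_p(k)|\le\frac{C\log^C(1/\theta)}{\theta}\le C(p_u-p)^{-3/4}.$$
The right side is integrable and does not depend on $k$. Hence $Z_p(k)\asymp Z_{p_0}(k)$.

At the fixed parameter $p_0$, the kernel $f$ has finite variance by (2). So $\sigma(k)\asymp|k|^2$ there, and (17) gives $Z_{p_0}(k)\asymp|k|^2$. Finally,
$$\psi(k)^2\asymp\frac1{\chi_p(k)}=\frac1{\chi_p}+Z_p(k)\asymp\theta^2+|k|^2.\qquad∎$$

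Substituting in (13) gives
$$B\asymp\int_{[-\pi,\pi]^d}\frac{dk}{\theta+|k|}\asymp\begin{cases}1,&d\ge2,\\ \log(1/\theta),&d=1.\end{cases}\tag{18}$$

This also proves Remark 1.3. We have $B=\sum_{n,h}u_n(h)^2$ and $\sum_v\tau(o,v)^2\asymp\sum_{n,h}q_n(h)^2$. These sums are comparable, by $u_n\le\sqrt b\,q_{n-1}$ in one direction and by (6) and Young's inequality in the other. Now let $p\uparrow p_u$.

### 6.2 Lattice dimension $d\ge2$

Write $y(p)=1/\chi_p$, so that $y(p)\to0$ as $p\uparrow p_u$. Proposition 5.3 and (18) give $-y'\asymp1$. Therefore $y(p_u-\varepsilon)\asymp\varepsilon$. By (5), $\frac12-\delta(p)\asymp\sqrt{y(p)}$, and part (ii) follows.

### 6.3 Lattice dimension $d=1$

In this case $B\asymp\log(1/y)$, so Proposition 5.3 gives
$$-\partial_p\big(y\log(e/y)\big)=-y'\log(1/y)\asymp1.$$
Thus $y\log(e/y)\asymp\varepsilon$ at $p=p_u-\varepsilon$, which means $y\asymp\varepsilon/\log(1/\varepsilon)$. Applying (5) proves part (iii) and completes the proof of the theorem. ∎

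## Appendix A. A lemma on two renewal processes

**Lemma A.1.** *Take two independent renewal processes on $\mathbb N$ whose delays and increments have exponential tails. Suppose their increments equal $1$ with positive probability. Then the probability that they have no common point in $[2,n]$ decays exponentially in $n$.*

*Proof.* Let $R_t,R'_t$ be the waiting times from $t$ until the next renewals at or after $t$. The pair is a Markov chain. For small $\zeta>0$, the function $V_t=e^{\zeta R_t}+e^{\zeta R'_t}$ is integrable and satisfies
$$\mathbb E[V_{t+1}\mid R_t,R'_t]\le e^{-\zeta}V_t+C.$$
The hitting time of a large enough finite set of states, and the return times to it, therefore have exponential tails.

From each state in that set, the chain reaches $(0,0)$ within a bounded time with probability bounded below. It suffices for the process that renews first to take unit steps until the other renews. The first common point from time $2$ onwards is thus reached within a geometric number of trials whose durations have uniformly exponential tails. ∎
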